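# Stability of boundary actions without cocompactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nguyen and Weisman proved that a cocompact lattice of a Euclidean building has a topologically stable action on each flag boundary. We prove stability for irreducible lattices of rank at least three, uniform or not, in semisimple groups over local fields, with a small restriction in characteristics 2 and 3. Examples are $\mathrm{SL}_n(\mathbb F_q[t])$ and $\mathrm{SL}_n(\mathbb Z)$ for $n\ge4$, on all flag varieties. We prove the stronger shadowing property, with a Hölder estimate. This settles a conjecture of Connell, Islam, Nguyen and Spatzier for irreducible lattices of real rank at least three.

## 1. Introduction

Let a group $\Gamma$ with finite symmetric generating set $\Sigma$ act on a compact metric space $(F,d)$.

- The action is *topologically stable* if it is a factor of every sufficiently $C^0$-close action of $\Gamma$ on $F$.
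- It is *expansive* if $\inf_{x\ne y}\sup_\gamma d(\gamma x,\gamma y)>0$.
- A *$\delta$-pseudo-orbit* is a family $(x_\gamma)_{\gamma\in\Gamma}$ with $d(x_{\gamma s},s^{-1}x_\gamma)\le\delta$ for all $s\in\Sigma$. It is *$\varepsilon$-shadowed* by $x$ if $d(x_\gamma,\gamma^{-1}x)\le\varepsilon$ for all $\gamma$.

### Previous results

Topological stability of boundary actions is known for:

- cocompact lattices of Euclidean buildings (Nguyen–Weisman [NW]);
- cocompact lattices in real semisimple groups (Bowden–Mann [BM] in rank one, Connell–Islam–Nguyen–Spatzier [CINS] in general);
- hyperbolic groups, and in a relative form relatively hyperbolic groups (Mann–Manning–Weisman [MMW1, MMW2]);
- meandering-hyperbolic actions (Kim [Ki]).

Brown–Rodriguez Hertz–Wang [BRW] treat nonuniform higher-rank lattices, but only for differentiable perturbations. The nonuniform $C^0$ statement is conjectured in the introduction of [CINS]. Nguyen and Weisman [NW, §1.1] record that no $C^0$ stability result, relative or otherwise, is known for nonuniform lattices of higher-rank symmetric spaces or buildings.

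The coding methods of [NW, Ki] use expansion at every point, which can fail for nonuniform lattices. For example, $\gamma\in\mathrm{SL}_n(\mathbb Z)$ has Jacobian $\|\gamma e_1\|^{-n}\le1$ at $[e_1]\in\mathbb{RP}^{n-1}$.

### New results

Let $\mathbf G$ be a simply connected, absolutely almost simple group over a global field $K$. We exclude types $B,C,F_4,G_2$ in characteristic 2, and type $G_2$ in characteristic 3. Let $S$ be a finite set of places at which $\mathbf G$ is isotropic, containing all such archimedean places. Put $G_v=\mathbf G(K_v)$ and $G=\prod_{v\in S}G_v$. Let $\Gamma\subset\mathbf G(K)$ be an $S$-arithmetic subgroup. It is an irreducible lattice in $G$, nonuniform exactly when $\mathbf G$ is $K$-isotropic.

A *flag variety* is $F=G/Q$, where $Q$ is a product of parabolic subgroups of the $G_v$. It carries the metric given by projective embeddings of its factors.

**Theorem A.** *Suppose $\sum_{v\in S}\operatorname{rank}_{K_v}\mathbf G\ge3$, and let $F$ be any flag variety. The action of $\Gamma$ on $F$ is expansive. For each $0<\varepsilon<1$ there are $C,\delta_0>0$ such that, for $0<\delta\le\delta_0$:*

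1. *Every $\delta$-pseudo-orbit is $C\delta^{1-\varepsilon}$-shadowed by a unique point.*
2. *If an action $\rho:\Gamma\to\operatorname{Homeo}(F)$ satisfies $d(\rho(s)x,sx)\le\delta$ for all $s\in\Sigma$ and $x\in F$, there is a continuous surjection $\phi:F\to F$ with $\phi\circ\rho(\gamma)=\gamma\circ\phi$ and $d(\phi(x),x)\le C\delta^{1-\varepsilon}$.*

Over function fields, this extends the theorem of [NW] to nonuniform arithmetic lattices of Bruhat–Tits buildings of dimension at least three. It also covers groups such as $\mathrm{SL}_3(\mathbb Z[1/p])$.

Expansivity and shadowing pass to finite-index overgroups and are unaffected by finite kernels. Margulis's arithmeticity theorem [Ma, Ch. IX] therefore gives the following.

**Corollary.** *The conclusions of Theorem A hold for every irreducible lattice in a connected semisimple Lie group with finite centre, no compact factors and real rank at least three, on every flag manifold.*

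We also strengthen the conclusion of [NW] in its original generality, by a short separate argument.

**Theorem B.** *Let $\Gamma$ act properly and cocompactly on a locally compact Euclidean building, and let $M$ be a flag boundary, as in [NW, Theorem 1.1]. The action on $M$ is conjugate to a subshift of finite type. It has the shadowing property and is topologically stable.*

Theorem A fails in rank one. A parabolic free generator of a lattice in $\mathrm{SL}_2(\mathbb R)$ can be perturbed to an element of finite order. We do not settle the nonuniform rank-two case, which includes $\mathrm{SL}_3(\mathbb Z)$.

### Method

We rescale pseudo-orbits to obtain a linear problem, as in [PT]. We solve that problem along random flats, which stay sublinearly close to $\Gamma$ in half of all directions. Random flats were used for filling problems in [LY]. A Hopf argument shows that the solution does not depend on the flat.

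At rational points of $F$, half of the directions may not suffice. We therefore allow larger errors near rational points, using a weight modelled on the Margulis functions of [EMM].

Throughout, $C$ and $c$ are positive constants that may change from line to line.

## 2. Arithmetic preliminaries

Let $|g|$ be word length in $G$ for a compact generating neighbourhood of the identity. Choose a Borel map $g\mapsto[g]\in\Gamma$ minimising $D(g):=|[g]^{-1}g|$. The group $\Gamma$ is finitely generated, and its word length is comparable to the restriction of $|\cdot|$ [LMR].

**Heights.** Let $\mathbf R_i$ be the standard maximal $K$-parabolic subgroups. Then $\mathcal P=\bigsqcup_i(\mathbf G/\mathbf R_i)(K)$ is the vertex set of the Tits building over $K$. Fix equivariant closed $K$-embeddings $\mathbf G/\mathbf R_i\to\mathbb P(\mathcal W_i)$, and let $e_p$ span the line of $p$.

Choose local norms, normalised as in the product formula, standard at almost all places and $\Gamma$-invariant outside $S$. With $g_v=1$ for $v\notin S$, put
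$$h_g(p)=\prod_v\|g_v^{-1}e_p\|_v,\qquad h=h_1 .$$
Thus $h_\gamma(p)=h(\gamma^{-1}p)$. We may assume $h\ge1$. The number of points of height at most $T$ is polynomially bounded in $T$. For distinct $p,p'$ of the same type, the product formula applied to $e_p\wedge e_{p'}$ gives, at any place of $S$,
$$d(p,p')\ge c\,h(p)^{-1}h(p')^{-1}.\tag{2.1}$$

**Reduction theory** ([MW, I.2.1], [Sp]). Let $\mathbf P_0$ be the standard minimal $K$-parabolic and $\mathbf T\subset\mathbf P_0$ a maximal $K$-split torus. Fix $v_1\in S$. For $Y\in X_*(\mathbf T)\otimes\mathbb R$, choose $t_Y\in\mathbf T(K_{v_1})$ with $\log|\chi(t_Y)|=\chi(Y)+O(1)$ for each character $\chi$.

Let $\mathbf R$ be a standard $K$-parabolic, possibly $\mathbf G$. Every element of $\mathbf G(\mathbb A)$ has a left $\mathbf R(K)$-translate $\omega t_Y\omega'$. Here $\omega$ and $\omega'$ lie in fixed compact subsets of $\mathbf P_0(\mathbb A)$ and $\mathbf G(\mathbb A)$, and all simple roots of the Levi subgroup of $\mathbf R$ are at least $-C$ on $Y$.

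If $bg=\omega t_Y\omega'$ with $b\in\mathbf G(K)$ and $g\in G$, then
$$D(g)\le C(1+|Y|),\qquad \log h_g(b^{-1}\mathbf R_i)=-\chi_i(Y)+O(1),\tag{2.2}$$
where $\chi_i$ is a positive multiple of the $i$-th fundamental weight. For the first bound, note that $b$ is bounded outside $S$, so it lies in finitely many cosets $b_j\Gamma$.

**Nondivergence.** Let $X$ be a product of affine spaces over the fields $K_v$, with the sup metric and Haar measure. A function $\psi\ge0$ is *good*, with constants $C,\lambda$, if for every ball $B$ and every $\epsilon>0$
$$|\{x\in B:\psi(x)<\epsilon\sup\nolimits_B\psi\}|\le C\epsilon^\lambda|B| .$$
Norms of polynomial maps of bounded degree are uniformly good [KT, §2]. It follows from the definition that a product of boundedly many good functions is good, and that its supremum is comparable to the product of the suprema.

We use the following theorem ([KM, Theorem 4.1], extended in [KT, §§5–6]). Let $\psi_\tau$ be continuous, uniformly good functions indexed by a poset of bounded length. Suppose that $\sup_B\psi_\tau\ge\varrho$ for all $\tau$, and that at each point only finitely many are less than $\varrho$. Let $\epsilon\le\varrho$. Then, outside a subset of $B$ of measure at most $C(\epsilon/\varrho)^\lambda|B|$, each point admits a possibly empty chain such that:

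- $\epsilon\le\psi_\tau\le\varrho$ for $\tau$ in the chain;
- $\psi_\tau\ge\varrho$ for every other $\tau$ comparable with the whole chain.

We need the following consequence, in the style of [DM].

**Lemma 1.** *Fix a product $q:X\to G$ of polynomial maps. Let $g,g'\in G$ and $E\ge0$, and suppose $\sup_{x\in B}h_{gq(x)g'}(p)\ge e^{-E}$ for all $p\in\mathcal P$. Then, for $T\ge0$,*
$$|\{x\in B:D(gq(x)g')>C(1+E+T)\}|\le Ce^{-T}|B|,$$
*with $C$ independent of $g,g',B,E,T$.*

*Proof.* If $\mathcal P$ is empty, $D$ is bounded. Otherwise apply the theorem to the poset of simplices of the Tits building, with $\psi_\tau=\prod_{p\in\tau}h_{gq(x)g'}(p)$ and $\varrho=e^{-C(1+E)}$. Outside a set of the required measure we obtain a chain $\sigma_1\subset\dots\subset\sigma_n=\sigma$ with $\psi_{\sigma_j}\le1$. Moreover $\psi_\tau\ge e^{-E'}$ for every $\tau$ comparable with the chain, where $E'=C(1+E+T)$. Put $\sigma_0=\emptyset$.

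Suppose $\sigma\cup\{p\}$ is a simplex, and take $j$ maximal with $p\notin\sigma_j$. Using $\tau=\sigma_j\cup\{p\}$ gives $\log\psi_p\ge-E'$. Since $\psi_\sigma\le1$, we also have $\log\psi_p\le CE'$ for $p\in\sigma$.

Apply reduction theory relative to the parabolic corresponding to $\sigma$, and expand $Y$ in simple coroots. By (2.2), all coefficients are at most $CE'$, and those indexed by $\sigma$ are at least $-CE'$. The simple roots of the Levi subgroup are at least $-C$ on $Y$, and its inverse Cartan matrix has nonnegative entries. So the remaining coefficients are also at least $-CE'$. Hence $|Y|\le CE'$, and (2.2) applies. ∎

The next lemma is due to Margulis and Tomanov–Weiss [TW] for real groups. We give their argument in our setting.

**Lemma 2.** *Let $A_1$ be a maximal split torus of $G_{v_1}$. There is $C$ such that every coset $gA_1$ contains a point with $D\le C$.*

*Proof.* Let $\lambda(g)>0$ be the least adelic height of $\operatorname{Ad}(g)^{-1}x$, over nonzero $x\in\mathfrak g(K)$. Write $bg=\omega t_Y\omega'$ using $\mathbf R=\mathbf G$. Since $t_Y^{-1}\omega t_Y$ is bounded, we have two facts.

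- Vectors outside the nilradical of $b^{-1}\mathbf P_0b$ have height at least $c$.
- $\lambda(g)\le Ce^{-\chi(Y)}$ for each simple root $\chi$. So a lower bound on $\lambda(g)$ bounds $D(g)$.

Any minimal parabolic $P'$ of $G_{v_1}$ is opposite to one containing $A_1$. Hence, for some $a\in A_1$, the map $\operatorname{Ad}(a)^{-1}$ more than doubles the norm of each nonzero vector in the nilradical of $P'$. By compactness, finitely many $a$ suffice for all $P'$. By the first fact, for each $g$ one of them satisfies $\lambda(ga)\ge\min(2\lambda(g),c')$. Iterate, and apply the second fact. ∎

## 3. Random flats

Until the end of §7.1, $Q$ is maximal. Thus $Q=Q_1\times G_2$, where $Q_1$ is a maximal proper parabolic of $G_{v_1}$ and $G_2$ is the product of the other factors. Put $k=K_{v_1}$. We call $G_2=1$ the *simple case*, and $G_2\ne1$ the *product case*.

**Roots.** Let $A\subset Q$ be a product of maximal split tori and $Z$ its centraliser. Let $\mathfrak a=\bigoplus\mathfrak a_v$ be its real cocharacter space, with a Weyl-invariant inner product. For $Y\in\mathfrak a$, choose $a_Y\in A$ with $\log|\chi(a_Y)|=\chi(Y)+O(1)$ for each character $\chi$. We use the following notation.

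- $\Phi_Q$ and $\Phi_U$ are the roots of $Q$ and of its unipotent radical. The group $Q$ is generated by $Z$ and the root groups $U_\nu$, $\nu\in\Phi_Q$. Put $U_0=Z$.
- $\alpha$ is the simple root in $\Phi_U$, and $W$ is the Weyl group of the Levi subgroup.
- $\mathfrak a_0$ is the hyperplane spanned by the Levi coroots. By the rank hypothesis, $\dim\mathfrak a_0\ge2$. Write $\bar\nu=\nu|_{\mathfrak a_0}$.
- $\varpi\perp\mathfrak a_0$ satisfies $\alpha(\varpi)=1$. Thus $\nu(\varpi)\ge0$ on $\Phi_Q$ and $\beta(\varpi)\ge1$ on $\Phi_U$.

Because the Dynkin diagram is connected, $\bar\alpha$ is nonzero on every irreducible component of the Levi root system of $Q_1$.

For $H\in\mathfrak a_0$, define $|H|_*$ as follows. In the simple case, it is the least norm of the projections of $H$ to these components. In the product case, it is the norm of the projection to $\mathfrak a_2=\bigoplus_{v\ne v_1}\mathfrak a_v$.

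**The tangent module.** Let $o=Q\in F$. Then $V=T_oF=\bigoplus_{\beta\in\Phi_U}V_\beta$, with $V_\beta\cong\mathfrak g_{-\beta}$ and projections $\pi_\beta$. Up to a bounded factor, $a_Y^{-1}$ multiplies norms on $V_\beta$ by $e^{\beta(Y)}$. Put
$$V_0=\bigoplus_{\bar\beta=0}V_\beta,\qquad V^H=\bigoplus_{\beta(H)=0}V_\beta,\qquad N(H)=\langle U_\nu:\nu\in\Phi_Q,\ \nu(H)\ne0\rangle .$$
The group $N(H)$ is normalised by the centraliser of $H$ in $Q$, so it is normal in $Q$.

**Lemma 3.** *(a) Every nonzero $Q$-submodule of $V$ projects nontrivially to $V_\alpha$.*

*(b) If $0\ne H\in\mathfrak a_0\cap\mathfrak a_{v_1}$, then $\bigcap_{n\in N(H)}nV^H=0$.*

*Proof.* (a) Over $\bar k$, the submodule is a sum of absolute root spaces $\mathfrak g_{-b}$. Take $b$ of least height. If $b$ is not simple, write $b=b'+b''$ with positive roots, where $b'$ is a root of the unipotent radical. Our restriction on the characteristic gives $[\mathfrak g_{b''},\mathfrak g_{-b}]=\mathfrak g_{-b'}$, contradicting minimality. So $b$ is simple and restricts to $\alpha$.

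(b) The intersection is invariant under $N(H)$ and under the centraliser of $H$, so it is a submodule. If it were nonzero, (a) would force all roots in $W\alpha$ to vanish on $H$. But these roots span the dual of $\mathfrak a_0\cap\mathfrak a_{v_1}$. ∎

Let $N^+$ and $N^-$ be generated by the positive and negative root groups of $Q$. Identify $X=N^-\times N^+$ with a product of affine spaces, and map it to $Q$ by multiplication. Balls $B$ are balls of $X$, and $B_0$ is a fixed ball. The set $XZ$ is open and conull in $Q$.

**Lemma 4.** *Let $\mathcal W$ be a rational representation of the $v$-component of $Q$. Let $\mathcal W^\flat$ be its largest submodule whose weights all vanish on $\mathfrak a_0$. For $H\in\mathfrak a_0$, let $\langle H\rangle_v$ be the least norm of its projections to the Levi components at $v$, or zero if there are none. Then, for $e\in\mathcal W$,*
$$\sup_{q\in B}\|a_H^{-1}q^{-1}e\|\ge c_B\bigl(\|e\|+\exp(c\langle H\rangle_v)\operatorname{dist}(e,\mathcal W^\flat)\bigr),$$
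*with $c$ independent of $B$.*

*Proof.* For each weight $\chi$, let $n_\chi(e)$ be the supremum over $B$ of the norm of the $\chi$-component of $q^{-1}e$. Since $ZB^{-1}$ is Zariski dense, $n_\chi(e)=0$ exactly when $\chi$ is not a weight of the module generated by $e$. Consequently:

- the seminorms $n_{w\chi}$, $w\in W$, have the same kernel and are equivalent;
- $\sum_\chi n_\chi$ is a norm;
- $\sum_{\bar\chi\ne0}n_\chi$ has kernel $\mathcal W^\flat$.

The numbers $-(w\chi)(H)$ have mean zero. If $\bar\chi\neq0$, their mean square is at least $c\langle H\rangle_v^2$. So their maximum is nonnegative, and is at least $c\langle H\rangle_v$ when $\bar\chi\ne0$. The estimate follows. ∎

By Lemmas 3 and 4 and goodness, we can fix $0<\theta\le1$ such that, in the simple case,
$$\int_B|a_H^{-1}q^{-1}w|^{-2\theta}\,dq\le C_B\,e^{-c|H|_*}|w|^{-2\theta}\qquad(0\ne w\in V).\tag{3.1}$$
Fix $m\ge10$ with $\sum_p h(p)^{-m/2}<\infty$.

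If we are in the simple case and $F=(\mathbf G/\mathbf R_i)(k)$ for some $i$, let $F_K\subset\mathcal P$ be its set of $K$-points. In all other cases put $F_K=\emptyset$. Call $\xi\in F$ *Diophantine* if, for some $c_\xi>0$, we have $d(\xi,p)\ge c_\xi h(p)^{-m/\theta}$ for all $p\in F_K$.

Fix a compact set $\mathcal K\subset G$ whose interior maps onto $F$.

**Lemma 5.** *There is $s_0>0$ such that the following hold for $g\in G$.*

*(a) For almost every $q\in Q$, we have $D(gqa_H)=o(|H|)$ as $H\to\infty$ in $\mathfrak a_0$.*

*(b) If $go$ is Diophantine, then for almost every $q$ we have $D(gqa_{H+t\varpi})=o(|H|)$, uniformly for $0\le t\le s_0|H|_*$.*

*(c) Let $Y\in\mathfrak a_0$, or, in the product case, $Y=H+t\varpi$ as in (b). If $g\in\Gamma\mathcal K$, then for at least half of $q\in B_0$ we have $D(gqa_{jY})\le C(1+\sqrt j)$ for all integers $j\ge0$. Here $C$ is independent of $g$.*

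*Proof.* Put $\delta_g(p)=d(g^{-1}p,o)$ for $p\in F_K$, and $\delta_g(p)=1$ for other $p\in\mathcal P$. We claim that, for $t\geq0$,
$$\sup_{q\in B}h_{gqa_{H+t\varpi}}(p)\ge c_B\,h_g(p)\,e^{-Ct}\bigl(1+e^{c|H|_*}\delta_g(p)\bigr).\tag{3.2}$$

Consider $v=v_1$ in the simple case, or $v\ne v_1$ in the product case. The groups $U_\nu\subset Q$ with $\bar\nu\ne0$ fix $\mathcal W_i^\flat$ pointwise. They include all simple root groups and all Levi root groups at $v$.

Suppose $x\in(\mathbf G/\mathbf R_i)(K_v)$ and $e_x\in\mathcal W_i^\flat$. By the Bruhat decomposition, the $Q$-orbit of $x$ contains a parabolic containing the $v$-component of $Z$. This parabolic contains the root groups just listed, so it contains the $v$-component of $Q$. That is impossible for $v\ne v_1$, and forces $x=o$ in the simple case.

By compactness, $\operatorname{dist}(e_x,\mathcal W_i^\flat)\ge c\|e_x\|$ outside any neighbourhood of this one possible exception.

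For $x$ near $o$, note that a vector of $V$ fixed by all these $U_\nu$ lies in $V_0$. It is therefore zero, by Lemma 3(b) with generic $H$. So finitely many elements $u_j$ of these groups have no common nonzero fixed vector in $V$, and
$$\operatorname{dist}(e_x,\mathcal W_i^\flat)\ge c\max_j\|u_je_x-e_x\|\ge c\|e_x\|\max_jd(u_jx,x)\ge c\|e_x\|\,d(x,o).$$
Multiplying the bounds of Lemma 4 over $S$ gives (3.2).

The right side of (3.2) is bounded below independently of $p,H,t$ in each of (a)–(c). For (b), this is clear if $h(p)\ge e^{Ct}$. Otherwise $\delta_g(p)\ge c_ge^{-Ctm/\theta}$, and the second summand suffices when $s_0$ is small. In (c) the lower bound is also independent of $g$.

For (a) and (b), apply Lemma 1 at the points $Y$ of a lattice in $\mathfrak a$, with $T=\sqrt{|Y|}$, and use Borel–Cantelli. The conclusions pass from $X$ to $XZ$ because $Z$ commutes with $A$. For (c), take $T=C+\sqrt j$ and sum over $j$. ∎

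**Constants.** Let $\Omega=\{H\in\mathfrak a_0:|H|_*>0\}$ and $\mathcal C(c)=\{H\in\Omega:|H|_*\ge c|H|\}$. In the simple case, the components of $\Omega$ are determined by the signs of $H$ on the rank-one Levi components. In the product case, $\Omega$ is connected unless $\mathfrak a_2$ is a line.

Fix $c_1>0$ so small that each component of $\Omega$ meets $\mathcal C(2c_1)$, and each $\ker\nu$ meeting a component meets it inside $\mathcal C(2c_1)$. Put $\mathcal C=\mathcal C(c_1)$ and $s_1=s_0c_1$. Each component of $\Omega$ meets $\mathcal C$ in a connected set.

Next fix $c_0>0$ so small that the following hold for $\beta\in\Phi_U$ and $\nu\in\Phi_Q\cup\{0\}$.

- **(C1)** In the simple case, every unit $H\in\mathfrak a_0$ has $(w\alpha)(H)\ge c_0$ for some $w\in W$.
- **(C2)** If $\bar\beta\notin\mathbb R_{\le0}\bar\nu$, some unit $H\in\mathfrak a_0$ has $\nu(H)\ge0$ and $\beta(H)\ge2c_0$.
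- **(C3)** If $\bar\beta\ne0$, every point of $\mathcal C(2c_1)\cap\{\beta\ge0\}$ can be joined within $\mathcal C\cap\{\beta\ge0\}$ to a unit vector on which $\beta\ge c_0$.

Put $\epsilon_0=\frac12\min(c_0,s_1)$. Finally fix $Y_0$ with $\alpha(Y_0)\ge2\epsilon_0$, as follows. In the simple case, $Y_0$ is a unit vector of $\mathfrak a_0$ with $\alpha(Y_0)\ge c_0$. In the product case, $Y_0=H_0+s_1\varpi$ with $H_0$ a unit vector of $\mathfrak a_2$.

## 4. Weighted pseudo-orbits and their linearisation

Let $0<\kappa\le1$ be small. The constants in the estimates of this section do not depend on $\kappa$.

Let $0<r\le1$. If $F_K=\emptyset$, put $\Delta_r\equiv r$. Otherwise define
$$t_p(x)=h(p)^{-m}(d(x,p)+r)^{-\theta},\qquad M_r(x)=\sum_{p\ne p'\in F_K}t_p(x)t_{p'}(x),\qquad \Delta_r=r\,(r^\theta M_r)^\kappa .$$
Summing over pairs lets the weight detect a second rational point even when $x$ is within $r$ of a first one.

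By (2.1), one of $d(x,p)$ and $d(x,p')$ is at least $c/(h(p)h(p'))$. Hence $c\le M_r\le Cr^{-\theta}$, and
$$c\,r^{1+\kappa}\le\Delta_r\le Cr.\tag{4.1}$$

Call $(x_\gamma)$ *$r$-admissible* if $d(x_{\gamma s},s^{-1}x_\gamma)\le\Delta_r(x_\gamma)$ for all $\gamma\in\Gamma$ and $s\in\Sigma$. In that case $t_{s^{-1}p}(x_{\gamma s})\asymp t_p(x_\gamma)$ by (4.1), so
$$e^{-C\kappa}\le\Delta_r(x_{\gamma s})/\Delta_r(x_\gamma)\le e^{C\kappa}.\tag{4.2}$$

**Blow-ups.** Fix a continuous norm on $TF$, and write $|w|_g$ for the norm of the image of $w$ under the derivative of $g^{-1}$.

Let $(x^n_\gamma)$ be $r_n$-admissible, with $r_n\to0$ and $\xi_n:=x^n_1\to\xi$. Use an analytic chart at $\xi$ with values in $T_\xi F$ and derivative the identity. Choose $\lambda_n\in k$ with $|\lambda_n|\asymp\Delta_{r_n}(\xi_n)$. By (4.2), along a subsequence the limits
$$f(\gamma)=\lim\frac{\gamma x^n_\gamma-\xi_n}{\lambda_n},\qquad\mu(\gamma)=\lim\frac{\Delta_{r_n}(x_\gamma^n)}{\Delta_{r_n}(\xi_n)}$$
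exist for all $\gamma$. We call $(\xi,f,\mu)$ a *blow-up*. It satisfies $|f(\gamma s)-f(\gamma)|_\gamma\le C\mu(\gamma)$ and $\mu(\gamma s)\le e^{C\kappa}\mu(\gamma)$.

**Proposition 6.** *There is $C_1$ such that, for sufficiently small $\kappa$, every blow-up admits $y\in T_\xi F$ with $|f(\gamma)-y|_\gamma\le C_1\mu(\gamma)$ for all $\gamma$.*

The proof occupies the rest of §4 and §§5–6.

Write $\xi=g_0o$ and identify $T_\xi F$ with $V$ by $g_0$. Then $|w|_{g_0q}=|q^{-1}w|$ for $q\in Q$. Put
$$\tilde f(q)=f([g_0q]),\qquad\tilde\mu(q)=\mu([g_0q]),\qquad\tilde D(q)=D(g_0q).$$
By [LMR], the word distance between $[g_0q]$ and $[g_0qq']$ is at most $C(1+\tilde D(q)+|q'|)$. Therefore
$$|q^{-1}(\tilde f(qq')-\tilde f(q))|\le e^{C(1+\tilde D(q)+|q'|)}\tilde\mu(q).\tag{4.3}$$
For the same reason, we may take $\kappa$ so small that
$$\tilde\mu(qa_{H+t\varpi})\le Ce^{C\tilde D(q)+\epsilon_0|H|}\tilde\mu(q)\qquad(H\in\mathfrak a_0,\ 0\le t\le s_1|H|).\tag{4.4}$$

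Set $\varphi_{q,\beta}(Y)=\pi_\beta q^{-1}\tilde f(qa_Y)$. For $|Y-Y'|$ bounded, (4.3) gives
$$|\varphi_{q,\beta}(Y)-\varphi_{q,\beta}(Y')|\le Ce^{-\beta(Y)+C\tilde D(qa_Y)}\tilde\mu(qa_Y).\tag{4.5}$$

We use the following *summation principle*. If the right side of (4.5) decays exponentially on the cone over a piecewise smooth path, then $\varphi_{q,\beta}$ has a single limit at infinity in that cone. Indeed, the increments are summable along rays, and two rays are joined at distance $j$ by $O(j)$ exponentially small increments.

**Lemma 7.** *Suppose $\varphi_{q,\alpha}(jY_0)\to\pi_\alpha q^{-1}y$ for almost every $q$. Then $y$ satisfies the conclusion of Proposition 6.*

*Proof.* Given $\gamma$, Fubini's theorem provides $q_0\in Q$ with $g_0q_0\in\gamma\mathcal K$ such that the hypothesis holds at $q_0q$ for almost every $q\in B_0$. Put $w=q_0^{-1}(f(\gamma)-y)$. Sum (4.5) along the ray, using Lemma 5(c), (4.4) and $\alpha(Y_0)\ge2\epsilon_0$. This gives $|\pi_\alpha q^{-1}w|\le C\mu(\gamma)$ on half of $B_0$.

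By goodness, the same bound holds on all of $B_0$ with a larger $C$. By Lemma 3(a), $w\mapsto\sup_{B_0}|\pi_\alpha q^{-1}w|$ is a norm on $V$. Finally $|w|\asymp|f(\gamma)-y|_\gamma$. All constants are independent of $\gamma$ and of the blow-up. ∎

Call $q$ *generic* if Lemma 5(a) holds for $g_0$ and $q$. For generic $q$ and $\bar\beta\ne0$, the function $\varphi_{q,\beta}$ has a limit $\ell_\beta(q)$ in the cone $\{H\in\mathfrak a_0:\beta(H)\ge c_0|H|\}$. Put
$$\ell(q)=q\sum_{\bar\beta\ne0}\ell_\beta(q),\qquad V(\nu)=\bigoplus_{\bar\beta\in\mathbb R_{\le0}\bar\nu}V_\beta .$$
The function $\ell$ is measurable. The space $V(\nu)$ is $U_\nu$-invariant and contains $V_0$.

**Lemma 8.** *Let $\nu\in\Phi_Q\cup\{0\}$ and $u\in U_\nu$. If $q$ and $qu$ are generic, then $q^{-1}(\ell(qu)-\ell(q))\in V(\nu)$.*

*Proof.* For any $a\in A$,
$$\begin{aligned}(qa)^{-1}(\ell(qu)-\ell(q))={}&(qa)^{-1}(\tilde f(qa)-\ell(q))+(qa)^{-1}(\tilde f(qua)-\tilde f(qa))\\&+(a^{-1}ua)(qua)^{-1}(\ell(qu)-\tilde f(qua)).\end{aligned}\tag{4.6}$$
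Let $\bar\beta\notin\mathbb R_{\le0}\bar\nu$. Choose $H$ by (C2), and take $a=a_{jH}$. Then $a^{-1}ua$ is bounded.

Each term on the right of (4.6) has norm at most $e^{c_0j+o(j)}$. For the middle term, use (4.3) and (4.4). For the other two, sum (4.5) in each component $\beta'$: from $j$ to infinity if $\beta'(H)\ge c_0$, and from $0$ to $j$ otherwise.

A nonzero $\beta$-component on the left would grow at least like $e^{2c_0j}$. So that component vanishes. ∎

## 5. Gaining decay in neutral directions

To remove the ambiguity in Lemma 8, we need convergence in directions where $\beta(H)=0$. The following property provides it.

> **(G)** There are $s\in\{0,s_1\}$ and $\eta>0$ such that, for almost every $q$, as $H\to\infty$ in $\mathcal C$:
>
> - $\tilde D(qa_{H+t\varpi})=o(|H|)$, uniformly for $0\le t\le s|H|$;
> - eventually $\tilde\mu(qa_{\hat H})\le e^{(s-\eta)|H|}$, where $\hat H=H+s|H|\varpi$.

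**Proposition 9.** *If $\xi$ is Diophantine, (G) holds with $s=s_1$. Otherwise, either (G) holds with $s=0$, or the hypothesis of Lemma 7 holds for some $y$.*

*Proof.* The first assertion follows from Lemma 5(b) and (4.4). Suppose $\xi$ is not Diophantine. Then we are in the simple case and $F_K\ne\emptyset$. With $s=0$, only the decay of $\tilde\mu$ needs proof.

**Step 1: sorting the rational points.** Put
$$t^n_p(\gamma)=h_\gamma(p)^{-m}\bigl(d(x_\gamma^n,\gamma^{-1}p)+r_n\bigr)^{-\theta},\qquad M^n(\gamma)=\sum_{p\ne p'}t^n_p(\gamma)t^n_{p'}(\gamma),$$
and omit $\gamma$ when $\gamma=1$. Then $\mu(\gamma)^{1/\kappa}=\lim M^n(\gamma)/M^n$ and $t_p^n(\gamma)\le C_\gamma t_p^n$.

Let $S^n=\sum_pt^n_p$ and $T^n=S^n-\max_pt_p^n$. We have $T^n\ge c$ and $M^n\ge S^nT^n$. Pass to a subsequence on which $T^n$ is bounded or tends to infinity. If $\xi\notin F_K$, then $T^n\to\infty$, because infinitely many $p$ satisfy $h(p)^{-m}d(\xi,p)^{-\theta}\ge1$.

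Call $p$ *close* at stage $n$ if $t^n_p\ge h(p)^{-m/2}$. A close point satisfies
$$d(\xi_n,p)+r_n\le h(p)^{-5}.\tag{5.1}$$
By (2.1), distinct close points are at least $cr_n^{2/5}$ apart. So for large $n$, at most one lies within $r_n^{1/2}$ of $\xi_n$.

Let $b_n\to\infty$ slowly. Consider the close points $p$ with $h(p)>b_n$ or $p=\xi$. They tend uniformly to $\xi$. After passing to a subsequence, they split as $\mathcal N_n\sqcup\mathcal E_n$, where:

- $d(\xi_n,p)/r_n\to\infty$ uniformly on $\mathcal N_n$;
- $\mathcal E_n$ has at most one element, at distance $O(r_n)$ from $\xi_n$.

Let $\mathcal R_n$ be the rest of $F_K$, and let $R^n(\gamma)=\sum_{p\in\mathcal R_n}t_p^n(\gamma)$. Points that are not close contribute $O(1)$ to $R^n$. So, if $b_n$ grows slowly enough,
$$R^n=o(T^n)\quad\text{when }T^n\to\infty.\tag{5.2}$$

We may also arrange that $d(\xi_n,p)\ge\frac12d(\xi,p)$ whenever $h(p)\le b_n$. If $\xi\in F_K$, then (2.1) gives $t_p^n\le Ch(p)^{-m/2}$ on $\mathcal R_n$. Dominated convergence and (2.1) yield
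$$\limsup_nR^n(\gamma)\le\sum_{p\ne\xi}h_\gamma(p)^{-m}d(\gamma^{-1}\xi,\gamma^{-1}p)^{-\theta}\le Ch_\gamma(\xi)^\theta\qquad(\xi\in F_K).\tag{5.3}$$

For the rest of this proof, constants may depend on the sequence. Passing to a subsequence leaves the two cases below.

**Step 2: the case $\xi\notin\mathcal E_n$ for all $n$.** Fix a ball $B$. Let $q\in B$, $H\in\mathfrak a_0$ and $\gamma=[g_0qa_H]$. Write $\lesssim$ for an inequality valid for large $n$, up to a factor $e^{C(1+\tilde D(qa_H))}$ with $C$ independent of $q$ and $H$.

The character of $Q$ on the line of $e_o$ is trivial on $X$ and vanishes on $\mathfrak a_0$. So, for $p$ tending to $\xi$, both $h_\gamma(p)/h(p)$ and its inverse are $\lesssim1$.

For $p\in\mathcal N_n$, put $w_p=p-\xi_n$ in the chart. Then $p-\gamma x^n_\gamma=w_p+O_\gamma(r_n)$, and the error is negligible compared with $w_p$. Hence
$$t_p^n(\gamma)\lesssim t_p^nJ_p\quad(p\in\mathcal N_n),\qquad J_p:=\bigl(|w_p|/|a_H^{-1}q^{-1}w_p|\bigr)^\theta .$$
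For $p\in\mathcal E_n$ we have $t^n_p(\gamma)\lesssim t_p^n$, since $d(\xi_n,p)=O(r_n)$.

We claim that
$$M^n(\gamma)\lesssim\sum_{p\in\mathcal N_n}t_p^nJ_p\Bigl(1+\sum_{p'\in\mathcal E_n}t^n_{p'}+\sum_{p'\in\mathcal N_n\setminus\{p\}}t^n_{p'}J_{p'}\Bigr)+o(M^n).\tag{5.4}$$

If $T^n\to\infty$, pairs meeting $\mathcal R_n$ contribute at most $C_\gamma R^nS^n=o(M^n)$, by (5.2). Every other pair meets $\mathcal N_n$, and (5.4) follows.

If $T^n$ is bounded, then $\xi\in F_K$ and $t^n_\xi\to\infty$. So $\xi\in\mathcal N_n$ and $M^n\to\infty$. Pairs missing $\mathcal N_n$ contribute $O_\gamma(1)$, and $R^n(\gamma)\lesssim1$ by (5.3). Again (5.4) follows.

The coefficients of the terms $J_p$ and $J_pJ_{p'}$ in (5.4) sum to at most $S^n+M^n\le CM^n$. By (3.1) and Cauchy–Schwarz, each $J_p$ and each $J_pJ_{p'}$ has integral at most $Ce^{-c|H|_*}$ over $B$. Fatou's lemma gives
$$\int_Be^{-C\tilde D(qa_H)}\tilde\mu(qa_H)^{1/\kappa}\,dq\le Ce^{-c|H|_*},$$
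with $c$ independent of $B$. Markov's inequality and Borel–Cantelli at lattice points $H$, together with Lemma 5(a), prove (G).

**Step 3: the case $\mathcal E_n=\{\xi\}$ for all $n$.** Now $d(\xi_n,\xi)=O(r_n)$. By (5.1) and (2.1), all other close points have bounded height, so $\mathcal N_n$ is eventually empty. Also $M^n\asymp r_n^{-\theta}$, so $|\lambda_n|\asymp r_n$. We may therefore assume that $y=\lim(\xi-\xi_n)/\lambda_n$ exists.

From $M^n(\gamma)\le2t^n_\xi(\gamma)R^n(\gamma)+R^n(\gamma)^2$, (5.3) and $h_\gamma(\xi)^{\theta-m}\le1$, we get
$$\mu(\gamma)^{1/\kappa}\le C(1+|f(\gamma)-y|_\gamma)^{-\theta}.\tag{5.5}$$

For $\beta\in W\alpha$, let $E_\beta=\{q\text{ generic}:\pi_\beta q^{-1}(\ell(q)-y)\ne0\}$. These sets are right translates of one another by representatives of $W$. We claim that $E_\alpha$ is null or conull.

It is $Z$-invariant by Lemma 8. Suppose $\nu\in\Phi_Q$ and $\bar\alpha\notin\mathbb R_{\le0}\bar\nu$. For $u\in U_\nu$ with $q$ and $qu$ generic, Lemma 8 gives
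$$\pi_\alpha(qu)^{-1}(\ell(qu)-y)=\pi_\alpha u^{-1}q^{-1}(\ell(q)-y).$$
The right side is polynomial in $u$. So $E_\alpha$ is null or conull in almost every coset of $U_\nu$, and is thus essentially $U_\nu$-invariant.

These groups $U_\nu$ and $Z$ generate $Q$. Indeed, $\bar\alpha$ is antidominant and nonzero on each component of the Levi root system, which has rank at least two. So it is proportional to no simple Levi root, and we obtain the whole Levi subgroup. Each remaining root group has a $W$-conjugate on our list. This proves the claim.

If $E_\alpha$ is null, the hypothesis of Lemma 7 holds. Otherwise almost every $q$ lies in all the $E_\beta$. By (C1), for large $H\in\mathfrak a_0$ we then have
$$|(qa_H)^{-1}(\tilde f(qa_H)-y)|\ge c_qe^{c_0|H|}.$$
Now (5.5) and Lemma 5(a) give $\tilde\mu(qa_H)\le e^{-\kappa\theta c_0|H|+o(|H|)}$, which is (G). ∎

## 6. Proof of Proposition 6

By Proposition 9 and Lemma 7, we may assume (G). From now on, generic points are also required to satisfy its estimates.

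On $\{\hat H:H\in\mathcal C,\ \beta(H)\ge0\}$ we have $\beta(\hat H)\ge s|H|$. So the right side of (4.5) decays exponentially there, and $\varphi_{q,\beta}(j\hat H)$ converges. The summation principle identifies the limit.

- If $\bar\beta\ne0$ and $H\in\mathcal C(2c_1)$, the limit is $\ell_\beta(q)$. To see this, move $H$ as in (C3), then decrease the coefficient of $\varpi$ to zero, using (4.4).
- If $\bar\beta=0$, the limit depends only on the component $\mathcal O$ of $\Omega$ containing $H$. Call it $\ell^{\mathcal O}_\beta(q)$.

Put $\ell^{\mathcal O}(q)=\ell(q)+q\sum_{\bar\beta=0}\ell_\beta^{\mathcal O}(q)$.

**Lemma 10.** *Let $\nu,u,q$ be as in Lemma 8, and put $z=q^{-1}(\ell^{\mathcal O}(qu)-\ell^{\mathcal O}(q))$. Then $z\in V(\nu)$. If some $H\in\mathcal O\cap\mathcal C(2c_1)$ has $\nu(H)\ge0$ and $\beta(H)\ge0$, then $\pi_\beta z=0$. In particular, $z=0$ whenever $\ker\nu$ meets $\mathcal O$.*

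*Proof.* The first assertion follows from Lemma 8. For the second, take $|H|=1$. Let $\pi$ be the projection to $\bigoplus_{\beta'(H)\ge0}V_{\beta'}$. Its kernel is $U_\nu$-invariant.

Apply $\pi$ to (4.6), with $\ell^{\mathcal O}$ in place of $\ell$ and $a=a_{j\hat H}$. Again $a^{-1}ua$ is bounded. By (G), (4.3) and the tails of the series (4.5), each term on the right is at most $e^{(s-\eta)j+o(j)}$. The left side is at least $ce^{sj}|\pi z|$. Hence $\pi z=0$.

For the last assertion, choose $H\in\ker\nu$. Then $V(\nu)\subset V^H$. ∎

We show that some $\ell^{\mathcal O}$ is essentially constant. In the product case we take $\mathcal O\ni H_0$. Lemma 7 then proves Proposition 6.

Below, invariance means invariance almost everywhere under each right translation. Lemma 10 gives $Z$-invariance. If we are in the product case and $\dim\mathfrak a_2\ge2$, every $\ker\nu$ meets the connected set $\Omega$, and we are done.

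In the remaining cases, it suffices to prove the following.

> (∗) $\ell^{\mathcal O}$ is $N(H_1)$-invariant for some $0\ne H_1\in\mathfrak a_0\cap\mathfrak a_{v_1}$.

Indeed, let $u\in U_\nu$ with $\nu(H_1)=0$. Since $N(H_1)$ is normal, the function $\ell^{\mathcal O}(qu)-\ell^{\mathcal O}(q)$ is $N(H_1)$-invariant. Its value lies in $qV(\nu)\subset qV^{H_1}$. Using a countable dense subset of $N(H_1)$, we see that its value lies almost everywhere in $q\bigcap_nnV^{H_1}$. This is zero by Lemma 3(b). So $\ell^{\mathcal O}$ is $Q$-invariant, and hence essentially constant.

We now verify (∗).

**Product case with $\dim\mathfrak a_2=1$.** Here $G_{v_1}$ has rank at least two. Take any $H_1$ as in (∗). A root with $\nu(H_1)\ne0$ vanishes at $H_0\in\mathcal O$, so Lemma 10 applies.

**Simple case, with a Levi component of rank at least two.** Take $H_1$ in that component and any $\mathcal O$. Suppose $\nu(H_1)\ne0$. Prescribe nonzero coordinates in the other components, with the signs required by $\mathcal O$. The equation $\nu(H)=0$ then has a nonzero solution in the chosen component. So $\ker\nu$ meets $\mathcal O$, and Lemma 10 applies.

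**Simple case, with all Levi components of rank one.** The relative root system is $A_3,B_3,C_3,BC_3$ or $D_4$, and $\alpha=\alpha_2$ is the middle node. Choose a component $\mathcal O$ meeting $\ker\alpha$. Then $-\mathcal O$ meets it too, so $\ell^{\mathcal O}$ and $\ell^{-\mathcal O}$ are both $U_\alpha$-invariant.

We claim that they are equal. In type $A_3$ this holds because $V_0=0$. In the other types, in standard coordinates, $\alpha=e_2-e_3$ and $V_0=V_{e_1+e_2}$. The vector
$$z(q)=q^{-1}(\ell^{\mathcal O}(q)-\ell^{-\mathcal O}(q))\in V_0$$
satisfies $u^{-1}z(q)=z(qu)\in V_0$ for $u\in U_\alpha$. But $u^{-1}z(q)-z(q)\in V_{e_1+e_3}$, so $U_\alpha$ fixes $z(q)$.

The space $\mathfrak g_{-e_1-e_2}\oplus\mathfrak g_{-e_1-e_3}$ injects into $V$ and is a module for the rank-one Levi subgroup of $\alpha$. In such a module, a nonzero $U_\alpha$-fixed weight vector has nonnegative weight for $\alpha^\vee$. Since $z(q)$ has weight $-1$, it vanishes. This proves the claim.

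Let $\nu$ be a root proportional to $\alpha_3$, or to $\alpha_4$ in type $D_4$. Every $\beta\in\Phi_U$ with $\bar\beta\ne0$ is nonzero on $\alpha_1^\vee$, so $V(\nu)=V_0$. Since $\nu$ is positive on one of $\pm\mathcal O$, Lemma 10 shows that $\ell^{\mathcal O}$ is $U_\nu$-invariant.

It is also invariant under $U_\alpha$ and $U_{w_0\alpha}$, where $w_0\in W$ acts as $-1$ on $\mathfrak a_0$. The element $w_0$ and the reflections in the roots $\nu$ just considered generate $W$. These reflections have representatives in $\langle U_{\pm\nu}\rangle$. Conjugating by them gives invariance under $U_{w\alpha}$ for all $w\in W$.

Finally take $H_1=\alpha_3^\vee$. Every root of $Q$ that is nonzero on $H_1$ is proportional to $\alpha_3$ or lies in $W\alpha$. This proves (∗), and with it Proposition 6. ∎

## 7. Proof of Theorem A

### 7.1. Shadowing for maximal $Q$

**Local expansion of pairs.** Let $0\ne w\in T_\xi F$. For almost every $q$ we have $\pi_\alpha q^{-1}w\ne0$, by Lemma 3(a). Lemma 5 then gives $|w|_\gamma\to\infty$ along $\gamma=[g_0qa_{jY_0}]$.

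By compactness of the projectivised tangent bundle, there are $\varrho>0$ and a finite set $\Sigma_1\subset\Gamma$ such that
$$d(x,x')\le\varrho\ \Longrightarrow\ d(\sigma^{-1}x,\sigma^{-1}x')\ge3d(x,x')\text{ for some }\sigma\in\Sigma_1.\tag{7.1}$$
These do not depend on $\kappa$. Fix $\kappa\le\varepsilon$ so small that Proposition 6 holds and, by (4.2), $\Delta_r(x_{\gamma\sigma})\le2\Delta_r(x_\gamma)$ for admissible families and $\sigma\in\Sigma_1$.

**Shadowing on finite sets.** There is $C_2$ with the following property. For each finite $\Lambda\subset\Gamma$ and all sufficiently small $r$, every $r$-admissible family has a point $z$ with
$$d(g^{-1}z,x_g)\le C_2\Delta_r(x_g)\qquad(g\in\Lambda).\tag{7.2}$$
Otherwise, form a blow-up of counterexamples with $r_n\to0$, and take $y$ from Proposition 6. For large $n$, the point $z=\xi_n+\lambda_ny$ satisfies (7.2), a contradiction. The constant $C_2$ depends on $C_1$, the field and the metric, but not on $\Lambda$.

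**Halving the error.** Apply (7.2) to each translate $(x_{\gamma g})_g$, obtaining points $z_\gamma$. Then $d(z_\gamma,x_\gamma)\le Cr$. By the definition of the weight, this implies $\Delta_r(x_\gamma)\le C\Delta_{r/2}(z_\gamma)$.

Let $s\in\Sigma$. Whenever $g$ and $sg$ lie in $\Lambda$,
$$d(g^{-1}z_{\gamma s},g^{-1}s^{-1}z_\gamma)\le2C_2\Delta_r(x_{\gamma sg}),$$
which is at most $\varrho$ for small $r$. Given $j$, take $\Lambda$ large enough that this applies to all products $g$ of at most $j$ elements of $\Sigma_1$. Using (7.1) $j$ times gives
$$d(z_{\gamma s},s^{-1}z_\gamma)\le2C_2(2/3)^j\Delta_r(x_{\gamma s})\le C_3(2/3)^j\Delta_{r/2}(z_\gamma),$$
with $C_3$ independent of $j$ and $\Lambda$. Choose $j$ with $C_3(2/3)^j\le1$.

Thus, for all small $r$, every $r$-admissible family is uniformly within $Cr$ of an $(r/2)$-admissible family. Iterating, we converge uniformly to a true orbit within $2Cr$ of the original family.

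By (4.1), a $\delta$-pseudo-orbit is $r$-admissible for $r=C\delta^{1/(1+\kappa)}$. It is therefore $C\delta^{1-\varepsilon}$-shadowed.

### 7.2. General flag varieties

Any two vertices of the spherical building of $G_v$ lie in an apartment. So each of the finitely many $G$-orbits of pairs of vertices contains a pair fixed by a maximal split torus. By Lemma 2, each such $G$-orbit contains a compact subset meeting all its $\Gamma$-orbits. It follows that $\Gamma$ moves:

- any two distinct vertices of the same type a definite distance apart;
- any nonincident pair a definite distance from the closed set of incident pairs.

A general $F$ embeds, bi-Lipschitz and equivariantly, in a product of flag varieties $F_i$ with maximal stabilisers. Its image consists of the tuples whose vertices at each place are pairwise incident. The first property gives expansivity.

Project a $\delta$-pseudo-orbit to each $F_i$ and shadow it by §7.1. The orbit of the resulting tuple stays within $C\delta^{1-\varepsilon}$ of $F$. For small $\delta$, the second property forces the tuple to lie in $F$. This proves part 1, with uniqueness following from expansivity.

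### 7.3. Stability

We use the argument of Walters [Wa], extended to groups in [CL]. For $x\in F$, the family $(\rho(\gamma)^{-1}x)_\gamma$ is a $\delta$-pseudo-orbit. Let $\phi(x)$ be its shadowing point. Uniqueness makes $\phi$ equivariant. Its graph is closed, so it is continuous. Taking $\gamma=1$ bounds $d(\phi(x),x)$.

The image of $\phi$ is nonempty, closed and invariant. So surjectivity follows from minimality of the standard action, whose usual proof we recall.

Let $a\in G$ be a regular element of a maximal split torus, contracting a neighbourhood of $Q\in G/Q$. Let $g\in G$, let $\mathcal U$ be a small neighbourhood of the identity, and let $\mathcal V\subset G$ be nonempty and open. By Howe–Moore mixing, for large $j$ we can write $\gamma gu=g'a^j$ with $\gamma\in\Gamma$, $u\in\mathcal U$ and $g'\in\mathcal V$. Then $\gamma gQ=g'a^ju^{-1}Q$ is close to $\mathcal VQ$. Hence every orbit is dense. ∎

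## 8. Proof of Theorem B

The building $\mathcal B$ is a locally finite CAT(0) polyhedral complex. Identify each flag with its barycentre at infinity. For $\xi\in M$, let $\sigma_\xi(x)$ be the direction at $x\in\mathcal B$ of the ray to $\xi$.

At a fixed $x$ there are finitely many directions of the relevant type. So the continuous map $\xi\mapsto\sigma_\xi(x)$ is locally constant. The value at one point of an open cell determines the values on that cell by parallel transport, since some apartment contains the cell and has $\xi$ in its boundary.

Fix $x_0\in\mathcal B$. It follows that the restrictions $\sigma_\xi|_{B(x_0,R)}$ define a finite clopen partition $\Pi_R$ of $M$. These partitions generate the topology, because rays are the forward integral curves of $\sigma_\xi$.

Choose $R_0$ with $\Gamma B(x_0,R_0)=\mathcal B$, and let $R>R_0+2$. Two distinct flags lie in the boundary of an apartment, and their directions differ at its points. So the translates of $\Pi_R$ separate points. The action is therefore expansive, and is conjugate to a subshift with alphabet $\Pi_R$.

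Now suppose flags $\xi_\gamma$ are given such that the fields $\sigma_{\xi_\gamma}|_{B(\gamma x_0,R)}$ agree on overlaps. By properness, this is a condition of finite type. The fields patch to a field $\sigma$ on $\mathcal B$.

The forward integral curves of $\sigma$ are local geodesics, hence geodesic rays. Two such curves at distance at most 1 follow rays to a common ideal point during the next unit of time. By convexity, their distance does not increase. Since $\mathcal B$ is connected, all the integral curves are asymptotic to a single $\xi\in M$, and $\sigma=\sigma_\xi$. Thus the subshift has finite type.

Given $R$, a sufficiently fine pseudo-orbit $(x_\gamma)$ yields such a compatible family $\xi_\gamma=\gamma x_\gamma$. Then $\gamma^{-1}\xi$ and $x_\gamma$ lie in the same member of $\Pi_R$ for all $\gamma$. This is the shadowing property.

As in §7.3, a nearby action admits a continuous equivariant map $\phi$ close to the identity. Its image is closed and invariant, and meets every member of $\Pi_R$.

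Let $\xi\in M$, and let $x$ be far along the ray from $x_0$ to $\xi$. Some $\xi'\in\phi(M)$ has $\sigma_{\xi'}(x)=\sigma_\xi(x)$. The segment $[x_0,x]$ followed by the ray to $\xi'$ is then geodesic. So $\xi'\to\xi$ as $x\to\xi$, and $\phi$ is surjective. ∎
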